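# Serre's partial Euler characteristics can be negative

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Serre's conjecture that the partial Euler characteristics $\chi_i(M,N)$ over a regular local ring are nonnegative. It fails for every $i\ge1$. In particular, the intersection multiplicity of two integral subschemes of a regular scheme can exceed the length of their scheme-theoretic intersection. It can do so by an arbitrarily large factor, in every positive residue characteristic. The conjecture is nevertheless true asymptotically in the sense of Schoutens.

## 1. Introduction

Let $(R,\mathfrak m)$ be a regular local ring, and let $M,N$ be finitely generated modules such that $M\otimes_RN$ has finite length. Put
$$\chi_i(M,N)=\sum_{l\ge i}(-1)^{l-i}\,\ell\big(\operatorname{Tor}^R_l(M,N)\big).$$
Then $\chi=\chi_0$ is Serre's intersection multiplicity. The following companion to the multiplicity conjectures goes back to Serre [Se]; see also [Li, Ho2, Du].

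**Conjecture.** For $i\ge1$ one has $\chi_i(M,N)\ge0$, with equality only if $\operatorname{Tor}_l^R(M,N)=0$ for all $l\ge i$.

The case $i=1$ is the basic inequality
$$\chi(M,N)\le \ell(M\otimes_RN).$$

### Previous results

The conjecture holds if $R$ contains a field (Serre [Se]). It also holds if $R$ is unramified, meaning that the residue characteristic $p$ is not in $\mathfrak m^2$. This is due to Lichtenbaum [Li], with the equality clause for $i=1$ supplied by Hochster [Ho2]. Analogues over singular rings are false [DHM, Du]. To my knowledge, the ramified regular case was open for every $i\geq 1$.

Schoutens [Sc] transferred several homological theorems from equal to mixed characteristic *asymptotically*, that is, for $p$ large compared with the complexity of the data. The underlying question is whether the restriction on $p$ is ever necessary. For the statements he treated it is not, by work of André [An] and Heitmann–Ma [HM].

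Serre's conjectures on $\chi_0$ also hold without restriction:

- Vanishing is due to Roberts [Ro] and Gillet–Soulé [GS].
- Nonnegativity is due to Gabber (see [Be]).
- Positivity was proved in 2026 by OpenAI [OA], with further proofs by Ma [Ma1] and Lau [La].

In a different direction, Ma [Ma2] showed that finiteness of associated primes of local cohomology fails over ramified regular local rings.

### New results

For a prime $p$ and $n\ge2$, let
$$R_{p,n}=\Big(\mathbb Z[a_1,\dots,a_n,b_1,\dots,b_n]\big/\big(p-\textstyle\sum_\nu a_\nu b_\nu\big)\Big)_{(a,b)} .$$
This is a ramified regular local ring of dimension $2n$. Its residue field is $\mathbb F_p$, and the $a_\nu,b_\nu$ form a regular system of parameters.

**Theorem A.** *Over $R=R_{p,n}$, let*
$$M=R/\big((a_1^p,\dots,a_n^p):p\big),\qquad N=R/(b_1^p,\dots,b_n^p,p).$$
*Then $\chi(M,N)=(p-1)p^{2n-2}$. The inequality $\chi(M,N)>\ell(M\otimes N)$ holds in each of the following cases:*

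1. *$n=4$ and $p\ge29$, so that $\dim R=8$;*
2. *$n=10$ and $p=3$;*
3. *$p$ is any odd prime and $n$ is sufficiently large.*

**Theorem B.** *For every prime $p$ and every $n\ge2$, there are a regular local ring $R'$ of dimension $4n$, essentially of finite type over $\mathbb Z$ with residue field $\mathbb F_p$, and prime ideals $P,Q\subset R'$, such that $R'/(P+Q)$ has finite length and*
$$\frac{\chi(R'/P,R'/Q)}{\ell\big(R'/(P+Q)\big)}\ \ge\ \frac{\sqrt n}{12\,p^{3/2}\lceil\log_pn\rceil}.$$
*In particular, this ratio is unbounded for each fixed $p$.*

**Theorem C.** *Suppose that $p=3$ and $i\ge1$ is arbitrary, or that $p$ is arbitrary and $i\in\{1,2\}$. For all large $n$ there are cyclic $R_{p,n}$-modules $M,N$ with $\ell(M\otimes N)<\infty$ and $\chi_i(M,N)<0$. There are also finitely generated modules with $\chi_i=0$ and $\operatorname{Tor}_i\ne0$.*

In Section 7 we use Schoutens's method to show that the conjecture does hold asymptotically. So for this conjecture the restriction on $p$ is necessary.

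### The idea

Let $s=\sum a_\nu b_\nu$, and consider multiplication by $s$ on the polynomial ring modulo $(a_\nu^p,b_\nu^p)$. In characteristic $p$ its Jordan blocks have size at most $p$. In characteristic zero their average size grows like $\sqrt n$.

The multiplicity in Theorem A reflects the first behavior. The colon by $p$ forces divided powers of $s$ to vanish on $M\otimes N$, so the length reflects the second.

The identity $s^p=\sum a_\nu^pb_\nu^p+p(\cdots)$ that we exploit also underlies, for $p=2$, Hochster's non-liftable module [Ho1]. The filtration in Lemma 4 is the standard one for tensor products of $SL_2$-modules. The passage to prime ideals is suggested by generic linkage [HU]. The proofs of Theorems A–C use only textbook commutative algebra.

## 2. The multiplicity

The following notation is used through Section 6. Fix $R=R_{p,n}$ and a power $q=p^e$ with $e\ge1$. Put
$$t_\nu=a_\nu b_\nu,\qquad s=\sum_\nu t_\nu,\qquad u_\nu=a_\nu^q,\qquad v_\nu=b_\nu^q,$$
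$$\mathfrak a=(a_1,\dots,a_n),\qquad \mathfrak b=(b_1,\dots,b_n),\qquad T=R/(u),\qquad U=R/(v).$$
The polynomial
$$E=p^{q-1}-\frac1p\Big(s^q-\sum_\nu u_\nu v_\nu\Big)$$
has integer coefficients. Since $s=p$ in $R$,
$$pE=\sum_\nu u_\nu v_\nu\quad\text{in }R.\tag{1}$$
Exchanging $a$ and $b$ is an automorphism of $R$ that fixes $E$. For $1\le j<q$, define the cyclic modules
$$M_j=p^jT\cong R/\big((u):p^j\big),\qquad N=U/pU.$$

**Lemma 1.** *If $X,Y$ are finitely generated modules supported on $V(\mathfrak a)$ and $V(\mathfrak b)$ respectively, then $\chi(X,Y)=\ell(X_{\mathfrak a})\,\ell(Y_{\mathfrak b})$.*

*Proof.* The module $X$ has a finite filtration whose quotients are modules over the regular local ring $R/\mathfrak a$. Each quotient has a finite free resolution over that ring. Hence $[X]=\ell(X_{\mathfrak a})[R/\mathfrak a]$ in the Grothendieck group of modules supported on $V(\mathfrak a)$. The same applies to $Y$ and $\mathfrak b$. Finally, $\chi$ is biadditive and $\chi(R/\mathfrak a,R/\mathfrak b)=1$. ∎

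Let $O=R_{\mathfrak a}/(u_1,\dots,u_{n-1})$. This is a one-dimensional Cohen–Macaulay local ring.

**Lemma 2.** *We have $\ell(O/p^jO)=jq^{n-1}$ and $\ell(O/EO)=q^n-q^{n-1}$. Moreover,*
$$\chi(M_j,N)\ge(q-j)\,q^{2n-2},\tag{2}$$
*with equality for $j=1$.*

*Proof.* The $b_\nu$ are units in $R_{\mathfrak a}$. Thus both $a_1,\dots,a_n$ and $a_1,\dots,a_{n-1},p$ are regular systems of parameters of $R_{\mathfrak a}$. This gives $\ell(T_{\mathfrak a})=q^n$ and $\ell(O/p^jO)=jq^{n-1}$.

By (1), $T_{\mathfrak a}=O/pEO$. Therefore $\ell(O/EO)=q^n-q^{n-1}$ and $\ell((T/pT)_{\mathfrak a})=q^{n-1}$. It follows that
$$\ell\big((M_j)_{\mathfrak a}\big)=q^n-\ell\big((T/p^jT)_{\mathfrak a}\big)\ge q^n-jq^{n-1},$$
with equality for $j=1$. By symmetry, $\ell(N_{\mathfrak b})=q^{n-1}$. Now apply Lemma 1. ∎

## 3. The length

Put $r=q/p$, $\tau_\nu=t_\nu^r$ and $L=p^{j+1}$. Define
$$\Gamma_m=\sum_{\substack{\alpha_1+\dots+\alpha_n=m\\ 0\le\alpha_\nu<p}}\ \prod_\nu\frac{\tau_\nu^{\alpha_\nu}}{\alpha_\nu!}\ \in\ \mathbb Z_{(p)}[a,b],$$
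$$B=\mathbb Z_{(p)}[a,b]/(u),\qquad C=\mathbb F_p[a,b]/(u,v).$$

**Lemma 3.** *The module $M_j\otimes_RN$ is a quotient of $C/(\Gamma_1,\dots,\Gamma_{L-1})$.*

*Proof.* The ring $B$ is torsion-free over $\mathbb Z$, and $\tau_\nu^p=0$ in $B$. Hence $\sigma=\sum\tau_\nu$ satisfies $\sigma^m=m!\,\Gamma_m$ in $B$.

Let $\xi=s^r-p^r$. Since $r$ is a power of $p$, we can write $\xi=\sigma+py$ with $y\in B$. In $B\otimes\mathbb Q$,
$$\xi_m:=\frac{\xi^m}{m!}=\sum_{l=0}^m\frac{p^l}{l!}\,y^l\,\Gamma_{m-l}.$$
For $l\ge1$ we have $p^l/l!\in p\mathbb Z_{(p)}$, also when $p=2$. So $\xi_m\in B$ and $\xi_m\equiv\Gamma_m\pmod{pB}$.

The identity $m\,\xi_m=\xi\,\xi_{m-1}$ holds in $B$, and $\xi$ maps to zero in $T$. Thus $m\,\xi_m=0$ in $T$. If $1\le m<p^{j+1}$, then $m$ divides $p^j$ in $\mathbb Z_{(p)}$, so $\xi_m$ annihilates $M_j=p^jT$.

The cyclic module $M_j\otimes N$ is therefore killed by $u$, $v$, $p$ and $\Gamma_1,\dots,\Gamma_{L-1}$. ∎

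Define integers $c_w$ by
$$\psi(x)=x^{1-p}(1+x+\dots+x^{p-1})^2,\qquad \psi(x)^n=\sum_wc_wx^w .$$

**Lemma 4.** *The dimension of $C/(\Gamma_1,\dots,\Gamma_{L-1})$ over $\mathbb F_p$ is at most each of the two numbers*
$$r^{2n}\sum_{k\ge0}(c_{kL}+c_{kL+1})\qquad\text{and}\qquad \frac{q^{2n}}L+r^{2n}(c_0+c_1).$$

*Proof.* Let $D$ be the divided power algebra over $\mathbb F_p$. It has basis $\gamma_0,\gamma_1,\dots$ and product $\gamma_k\gamma_l=\binom{k+l}k\gamma_{k+l}$. On a tensor product of $D$-modules, let $\gamma_m$ act as $\sum_k\gamma_k\otimes\gamma_{m-k}$.

For a $D$-module $X$, let $X^{(L)}$ be the common kernel of $\gamma_1,\dots,\gamma_{L-1}$. This is a left exact functor.

*Step 1: basic modules.* Let $\nabla_m$ be the space of polynomials in $z$ of degree less than $m$, with $\gamma_kz^d=\binom dkz^{d-k}$. By Lucas's theorem, $\nabla_m^{(L)}$ is spanned by the $z^d$ with $L\mid d$. Hence
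$$\dim\nabla_m^{(L)}=\lceil m/L\rceil.$$

Write $[m]=x^{m-1}+x^{m-3}+\dots+x^{1-m}$, with $[0]=0$. Call $X$ *good with character* $\sum_\lambda[m_\lambda]$ if it has a finite filtration with quotients $\nabla_{m_\lambda}$.

*Step 2: tensor products.* View $\nabla_m\otimes\nabla_{m'}$ as a space of polynomials $f(z,z')$. Then $\gamma_kf$ is the coefficient of $\varepsilon^k$ in $f(z+\varepsilon,z'+\varepsilon)$. So the following maps are $D$-linear:
$$0\to\nabla_{m-1}\otimes\nabla_{m'-1}\xrightarrow{\ \cdot(z-z')\ }\nabla_m\otimes\nabla_{m'}\xrightarrow{\ z'\mapsto z\ }\nabla_{m+m'-1}\to0 .$$
The first is injective, the second is surjective, and their composite is zero. A dimension count shows that the sequence is exact.

Also $[m][m']=[m-1][m'-1]+[m+m'-1]$. By induction, a tensor product of good modules is good, and characters multiply.

*Step 3: the module $C$.* Let $C_1=\mathbb F_p[a_1,b_1]/(a_1^q,b_1^q)$. Let $\gamma_k$ act on it as $\tau_1^k/k!$ for $k<p$, and as zero for $k\ge p$. This makes $C_1$ a $D$-module. Then $C=C_1^{\otimes n}$, and $\gamma_m$ acts on $C$ as $\Gamma_m$. With the transposed action on the dual space, the dimension we must bound is $\dim (C^*)^{(L)}$.

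The ring $C_1$ is free of rank $r^2$ over $\mathbb F_p[a_1^r,b_1^r]/(a_1^q,b_1^q)$. On this subring, $\tau_1$ has one Jordan block of size $p$ and two of each size $1,\dots,p-1$. The dual of a block of size $m\le p$ is $\nabla_m$. Hence $C_1^*$ is good with character
$$r^2\Big([p]+2\sum_{m<p}[m]\Big)=r^2\sum_{|w|<p}(p-|w|)\,x^w=r^2\psi(x).$$
By Step 2, $C^*$ is good with character $\sum_\lambda[m_\lambda]=r^{2n}\psi^n$.

*Step 4: counting.* Left exactness gives
$$\dim(C^*)^{(L)}\le\sum_\lambda\lceil m_\lambda/L\rceil.$$
For $w\ge0$, the coefficients of $x^w$ and $x^{w+1}$ in $[m]$ add up to $1$ if $m>w$, and to $0$ otherwise. Thus
$$\#\{\lambda:m_\lambda>w\}=r^{2n}(c_w+c_{w+1}).$$
Summing over $w=0,L,2L,\dots$ gives the first bound. The second follows from $\lceil m/L\rceil\le m/L+1$ and $\sum m_\lambda=q^{2n}$. ∎

We now estimate the $c_w$. For $|\theta|\le\pi$,
$$0\le\psi(e^{\mathrm i\theta})=p^2-4\sum_{k=1}^{p-1}(p-k)\sin^2\frac{k\theta}2\le p^2\exp\Big(-\frac{2\theta^2}{p\pi^2}\Big).$$
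For the last inequality, keep only the term $k=1$ and use $|\sin(\theta/2)|\ge|\theta|/\pi$ and $p-1\ge p/2$. Fourier inversion and the Gaussian integral give
$$c_w\le c_0\le p^{2n}\sqrt{p/n}.\tag{3}$$
Together with Lemmas 3 and 4, this yields
$$\ell(M_j\otimes N)\le q^{2n}\Big(p^{-j-1}+2\sqrt{p/n}\Big).\tag{4}$$

## 4. Proof of Theorem A

Take $q=p$ and $j=1$. Then $r=1$, $L=p^2$ and $M=M_1$. Lemma 2 gives $\chi(M,N)=(p-1)p^{2n-2}$.

**Case 1.** Let $n=4$ and $p\geq 29$. Then $c_w=0$ for $w>4(p-1)$, and $4(p-1)<p^2$. Lemmas 3 and 4 and (3) give $\ell(M\otimes N)\le2c_0$.

The number $c_0$ is the coefficient of $x^{4p-4}$ in $(1-x^p)^8/(1-x)^8$. Hence
$$c_0=\binom{4p+3}7-8\binom{3p+3}7+28\binom{2p+3}7-56\binom{p+3}7=\frac{151p^7+70p^5+49p^3+45p}{315}.$$
The inequality $2c_0<p^7-p^6$ is equivalent to
$$\frac{315}p+\frac{140}{p^2}+\frac{98}{p^4}+\frac{90}{p^6}<13,$$
which holds for $p\ge29$.

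**Case 2.** Let $p=3$ and $n=10$. Then $c_w$ is the coefficient of $x^w$ in $(x^{-1}+1+x)^{20}$. Therefore
$$\begin{aligned}\ell(M\otimes N)&\le c_0+c_1+c_9+c_{10}+c_{18}+c_{19}\\&=377379369+363985680+18062160+8533660+210+20\\&=767961099.\end{aligned}$$
This is less than $\chi(M,N)=2\cdot3^{18}=774840978$.

**Case 3.** By (4), $\ell(M\otimes N)\le(1+o(1))\,p^{2n-2}$ as $n\to\infty$. Since $p-1\ge2$, the claim follows. ∎

## 5. Prime ideals: proof of Theorem B

We use the standard theory of multiplicities [Se, Ch. IV–V]. Let $x_1,\dots,x_n$ be a system of parameters of a Noetherian local ring $Z$, and let $G$ be a finitely generated $Z$-module. The Koszul Euler characteristic $e(x;G)=\sum(-1)^l\ell(H_l(x;G))$ is additive in $G$, and it satisfies the associativity formula
$$e(x;G)=\sum_{\dim Z/\mathfrak p=n}\ell(G_{\mathfrak p})\,e(x;Z/\mathfrak p),\qquad e(x;Z/\mathfrak p)\ge1 .$$

**Lemma 5.** *Let $F\in\mathfrak a$ satisfy $\lambda:=\ell(O/FO)<q^n$. Let $I$ be the kernel of*
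$$R[X_1,\dots,X_n]\to R[1/F],\qquad X_\nu\mapsto u_\nu/F.$$
*Then $I$ is a prime ideal contained in $(\mathfrak a,X)$. The finitely generated $R$-modules $H_l=H_l(X;R[X]/I)$ are killed by $(u)$, and*
$$\sum_l(-1)^l\ell\big((H_l)_{\mathfrak a}\big)\ge q^n-\lambda .$$

*Proof.* The ideal $I$ is prime because $R[1/F]$ is a domain. The modules $H_l$ are killed by $X_\nu$ and by $u_\nu-FX_\nu$, hence by $u_\nu$.

Let $\Lambda=R[X]_{(\mathfrak a,X)}$, a regular local ring of dimension $2n$. Put
$$Z=\Lambda/(u_\nu-FX_\nu: 1\le\nu\le n).$$
The ring $Z/XZ=T_{\mathfrak a}$ has length $q^n$. So $Z$ is a complete intersection with parameters $X$, and $e(X;Z)=q^n$.

After inverting $F$, the elements $u_\nu-FX_\nu$ generate $I$. Hence $\Lambda/I\Lambda=Z/Z_0$, where $Z_0$ is the $F$-power torsion of $Z$. As $u_\nu=FX_\nu$ in $Z$, the module $Z_0$ is supported on $V(\mathfrak a\Lambda)$. The $X_\nu$ are regular parameters of $\Lambda/\mathfrak a\Lambda$. Therefore
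$$e(X;Z_0)=\ell\big((Z_0)_{\mathfrak a\Lambda}\big)\le\ell(Z_{\mathfrak a\Lambda}).$$

To bound the last length, set $W=1/X_n$ and $X'=(X_1,\dots,X_{n-1},W)$. Put
$$\Lambda'=R[X']_{(\mathfrak a,X')},\qquad Z'=\Lambda'/(u_1-FX_1,\ \dots,\ u_{n-1}-FX_{n-1},\ F-Wu_n).$$
Then $Z'_{\mathfrak a\Lambda'}=Z_{\mathfrak a\Lambda}$. Also $Z'/X'Z'=O/FO$, so as before $e(X';Z')=\lambda$. The associativity formula gives $\ell(Z'_{\mathfrak a\Lambda'})\le\lambda$.

Consequently $e(X;\Lambda/I\Lambda)\ge q^n-\lambda>0$. This is the asserted inequality. It also shows that $I\Lambda\ne\Lambda$, so $I\subset(\mathfrak a,X)$. ∎

*Proof of Theorem B.* Let $j=\lceil\log_pn\rceil$, and let $q$ be the least power of $p$ with $q\ge2j$. Then $q<2pj$. Define
$$I=\ker\big(R[X]\to\operatorname{Frac}R,\ X_\nu\mapsto u_\nu/p^j\big),$$
$$J=\ker\big(R[Y]\to\operatorname{Frac}R,\ Y_\nu\mapsto v_\nu/E\big).$$
By Lemma 2, Lemma 5 applies to $I$ with $\lambda=jq^{n-1}$. After exchanging $a$ and $b$, it applies to $J$ with $\lambda=q^n-q^{n-1}$. Put
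$$R'=R[X,Y]_{(\mathfrak m,X,Y)},\qquad P=(I,Y)R',\qquad Q=(J,X)R' .$$
The ring $R'$ is regular of dimension $4n$, and $P$ and $Q$ are prime.

*The length.* Suppose $p^jf=\sum f_\nu u_\nu$ in $R$. Then $f-\sum f_\nu X_\nu\in I$, so $f\in P+Q$. Thus $P+Q$ contains $(u):p^j$.

The ideal $J$ contains $v_\nu-EY_\nu$. By (1), it also contains $p-\sum u_\nu Y_\nu$. Thus $P+Q$ contains $v$ and $p$, as well as $X$ and $Y$.

So $R'/(P+Q)$ is a quotient of $M_j\otimes N$. Since $p^{-j-1}\le1/n$, (4) gives
$$\ell\big(R'/(P+Q)\big)\le3q^{2n}\sqrt{p/n}.$$

*The multiplicity.* Let $\Phi$ be a finite free resolution of $R'/P$ over $R[X]_{(\mathfrak m,X)}$. Let $\Psi$ be one of $R'/Q$ over $R[Y]_{(\mathfrak m,Y)}$.

After extending scalars to $R'$, the complexes $\Phi\otimes K(Y)$ and $\Psi\otimes K(X)$ resolve $R'/P$ and $R'/Q$, where $K$ denotes the Koszul complex. Their tensor product is quasi-isomorphic to $(\Phi/X\Phi)\otimes_R(\Psi/Y\Psi)$. By additivity of Euler characteristics,
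$$\chi^{R'}(R'/P,R'/Q)=\sum_{l,l'}(-1)^{l+l'}\chi^R\big(H_l(X;R[X]/I),\,H_{l'}(Y;R[Y]/J)\big).$$
By Lemmas 1 and 5, this is at least
$$(q^n-jq^{n-1})\,q^{n-1}\ge \frac{q^{2n}}{2q}.$$

The ratio of multiplicity to length is therefore at least $\sqrt n/(6q\sqrt p)$. Since $q<2pj$, the theorem follows. ∎

## 6. Higher indices: proof of Theorem C

By (1), $pE=0$ on both $T$ and $U$. We will show that the resulting periodic complexes are nearly exact, and use them to shift the index $i$.

For $F\in\{p,E\}$, let $F'$ denote the other element, and put $H_F=(0:_TF)/F'T$. There are exact sequences
$$0\to H_F\to T/F'T\xrightarrow{\,F\,}FT\to0,\qquad 0\to FT\to T\to T/FT\to0,\tag{5}$$
and symmetric ones for $U$.

**Lemma 6.** *Let $h$ be the number of Jordan blocks of size less than $q$ for $s$ acting on $\bar B=B/pB$. Then $\ell(H_p)\le h$ and $\ell(H_E)\le h$. Moreover $h\le\big(q(q-1)/2\big)^n$, and $h=2^n$ if $q=3$.*

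*Proof.* Let $g=p-s$, so that $T$ is a localization of $B/gB$. Both $p$ and $g$ are nonzerodivisors in $B$, because $B$ is $\mathbb Z$-torsion-free and $s$ is nilpotent. In $B$ we have
$$pE=p^q-s^q=g\,\Theta,\qquad \Theta=p^{q-1}+p^{q-2}s+\dots+s^{q-1}.$$
Multiplication by $p$ and by $g$ give isomorphisms
$$\frac{gB:p}{(g,E)}\ \cong\ \frac{pB\cap gB}{(pg,\,pE)}\ \cong\ \frac{pB:g}{(p,\Theta)}=\frac{0:_{\bar B}s}{s^{q-1}\bar B}.$$
Next, $Ef=gf'$ holds if and only if $\Theta f=pf'$. Hence
$$\frac{gB:E}{(g,p)}=\frac{pB:\Theta}{(p,g)}=\frac{0:_{\bar B}s^{q-1}}{s\bar B}.$$
Since $s^q=0$ on $\bar B$, both right-hand sides have dimension $h$. The left-hand sides localize to $H_p$ and $H_E$.

It remains to count blocks. The algebra $\mathbb F_p[s]/(s^q)$ is a Hopf algebra with $s$ primitive, so the tensor product of a free module with any module is free. Over this algebra, $\bar B$ is the $n$-th tensor power of $\mathbb F_p[a_1,b_1]/(a_1^q)$. That module is the sum of a free module and Jordan blocks $J_1\oplus\dots\oplus J_{q-1}$, where $J_k$ has size $k$. This gives the general bound.

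For $q=3$ we have $J_2\otimes J_2\cong J_1\oplus J_3$. So each of the $2^n$ tensor products of copies of $J_1$ and $J_2$ has exactly one nonfree block. ∎

### Shifting inequalities

Let $0\to X'\to X\to X''\to0$ be an exact sequence of finitely generated modules, with $\ell(X\otimes Z)<\infty$. Let $\delta_i$ be the length of the image of $\operatorname{Tor}_i(X'',Z)\to\operatorname{Tor}_{i-1}(X',Z)$. The long exact sequence gives
$$\chi_i(X,Z)=\chi_i(X',Z)+\chi_i(X'',Z)-\delta_i.$$
For $i\geq 1$ we have $0\le\delta_i\le\ell(\operatorname{Tor}_{i-1}(X',Z))=\chi_{i-1}(X',Z)+\chi_i(X',Z)$. Thus
$$\chi_i(X,Z)\le\chi_i(X',Z)+\chi_i(X'',Z)\qquad(i\ge0),\tag{6}$$
$$\chi_i(X'',Z)\le\chi_i(X,Z)+\chi_{i-1}(X',Z)\qquad(i\ge1).\tag{7}$$

Write $\rho_i(Z)=\chi_i(\mathbb F_p,Z)$. This is the rank of the $i$-th syzygy module in the minimal free resolution of $Z$. So it lies between $0$ and the $i$-th Betti number. By (6), every module $H$ of finite length satisfies $\chi_i(H,Z)\le\ell(H)\rho_i(Z)$.

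Applying (7) to both sequences in (5), we obtain for $i\ge1$
$$\chi_{i+1}(T/FT,Z)\le\chi_i(T/F'T,Z)+\chi_{i+1}(T,Z)+h\,\rho_{i-1}(Z).\tag{8}$$
The same inequality holds with $U$ in place of $T$.

**Lemma 7.** *For all $i\ge1$, $\chi_i(T,N)\le2^nh$.*

*Proof.* The sequence $u,v$ is regular, so $\operatorname{Tor}_l(T,U)=0$ for $l>0$. Hence $\chi_i(T,FU)=\chi_{i+1}(T,U/FU)$ for $i\ge1$. By (6) and the first sequence of (5) for $U$,
$$\chi_i(T,U/F'U)\le h\binom ni+\chi_{i+1}(T,U/FU).$$
Iterate until the index exceeds $n=\operatorname{pd}T$. ∎

### Proof of Theorem C

*Any $p$, and $i\in\{1,2\}$.* Take $(q,j)=(p,1)$ if $p$ is odd, and $(q,j)=(8,3)$ if $p=2$. In both cases
$$\eta:=\frac{q-j}{q^2}-p^{-j-1}>0.$$
By (2) and (4), as $n\to\infty$,
$$\chi_1(M_j,N)=\ell(M_j\otimes N)-\chi(M_j,N)\le-(\eta-o(1))\,q^{2n}.\tag{9}$$
By (7) and Lemmas 6 and 7,
$$\chi_2(T/p^jT,N)\le\chi_2(T,N)+\chi_1(M_j,N)\le\big(q(q-1)\big)^n-(\eta-o(1))\,q^{2n}.$$
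Both bounds are negative for large $n$.

*The case $p=3$, any $i$.* Take $q=3$ and $j=1$. Then $h=2^n$ and $\eta=1/9$.

Apply (8) for $U$, with $Z=\mathbb F_p$. This gives
$$\rho_{l+1}(U/FU)\le\rho_l(U/F'U)+\binom n{l+1}+2^n\binom{2n}{l-1}\qquad(l\ge1).$$
We have $\rho_0(U/FU)=0$ and $\rho_1(U/FU)=1$. By induction, $\rho_l(N)=O(n^l2^n)$ for each fixed $l$.

Now apply (8) with $Z=N$. By Lemma 7, its two error terms are $O(n^l4^n)=o(9^n)$ at any fixed index $l\geq 1$. Hence
$$\chi_{l+1}(T/FT,N)\le\chi_l(T/F'T,N)+o(9^n).$$
To start the induction, use (5), (6) and (9):
$$\chi_1(T/ET,N)\le h+\chi_1(pT,N)\le-\big(\tfrac19-o(1)\big)9^n .$$
Therefore $\chi_i(M,N)\le-(\tfrac19-o(1))9^n$, where $M=T/ET$ for odd $i$ and $M=T/pT$ for even $i$.

*The equality clause.* Suppose $\chi_i(M,N)=-\beta<0$. Then $\operatorname{pd}N>i$, so $\alpha=\rho_i(N)>0$. The module $M'=M^{\oplus\alpha}\oplus\mathbb F_p^{\oplus\beta}$ satisfies $\chi_i(M',N)=0$ and $\operatorname{Tor}_i(M',N)\ne0$. ∎

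## 7. The conjecture holds asymptotically

Let $V$ be a discrete valuation ring. Following [Sc], a local $V$-algebra has *complexity at most $c$* if it has the form $(V[X]/I)_{\mathfrak n}$, where:

- there are at most $c$ variables;
- the prime $\mathfrak n$ contains $I$ and the maximal ideal of $V$;
- $I$ and $\mathfrak n$ are generated in degree at most $c$.

A module has complexity at most $c$ if it is presented by a matrix of size at most $c$ whose entries are quotients of polynomials of degree at most $c$.

**Proposition 8.** *For each $c$ there is $p_0(c)$ with the following property. Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with $p\ge p_0(c)$. Let $R$ be a regular local $V$-algebra, and let $M,N$ be $R$-modules. Assume that $R,M,N$ have complexity at most $c$ and that $\sum_l\ell(\operatorname{Tor}_l(M,N))\le c$. Then the conjecture holds for $M$ and $N$.*

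This is a direct application of Schoutens's transfer method. We use the following results, numbered as in the 2003 preprint of [Sc].

1. Let $V_p$ be complete mixed characteristic discrete valuation rings with residue fields $\kappa_p$ of characteristic $p$. Their nonprincipal ultraproduct $\mathfrak O$ is also the ultraproduct of the $\kappa_p[[t]]$, after enlarging the index set if necessary (Ax–Kochen–Ershov; 2.3 and 2.4).
2. For either description of $\mathfrak O$, a local $\mathfrak O$-affine algebra maps faithfully flatly to the ultraproduct of its approximations (4.2).
3. If this algebra is $\mathfrak O$-torsion-free, then regularity of almost all its approximations does not depend on the description of $\mathfrak O$ (5.5 and 6.5).
4. Modules of bounded complexity have minimal free resolutions of bounded complexity up to any fixed level (11.3).

*Proof.* Suppose there are counterexamples $(V_p,R_p,M_p,N_p)$ for infinitely many $p$. By Serre's theorem $R_p$ contains no field. It is a domain, so it is flat over $V_p$.

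Since $\dim R_p\le c+1$, the minimal free resolutions $\Phi_p$ of $M_p$ and $\Psi_p$ of $N_p$ have bounded complexity, by result 4. Taking ultraproducts of coefficients gives a torsion-free local $\mathfrak O$-affine algebra $R$ and finite free complexes $\Phi,\Psi$ over $R$.

Let $R_p^{\rm eq},\Phi_p^{\rm eq},\Psi_p^{\rm eq}$ be their approximations over $\kappa_p[[t]]$. By result 3, almost all $R_p^{\rm eq}$ are regular.

Both maps in result 2 extend the maximal ideal to the maximal ideal, so they preserve lengths. Homology of finite free complexes commutes with flat base change and with ultraproducts. Hence, for almost all $p$, the complexes $\Phi_p^{\rm eq}$ and $\Psi_p^{\rm eq}$ are resolutions, and
$$\ell\big(H_l(\Phi_p^{\rm eq}\otimes\Psi_p^{\rm eq})\big)=\ell\big(\operatorname{Tor}_l(M_p,N_p)\big)\quad\text{for all }l.$$
This gives a counterexample in equal characteristic, contradicting Serre's theorem. ∎

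Our examples are unaffected by base change from $\mathbb Z_{(p)}$ to $\mathbb Z_p$. Theorem C therefore forces $p_0(c)\to\infty$ as $c\to\infty$.

## 8. Remaining questions

All our examples have $\dim M+\dim N=\dim R$. I do not know whether the conjecture can fail when this sum is smaller, for instance when $M$ and $N$ have finite length. We have also not treated $i\ge3$ for $p\ne3$, nor determined whether $8$ is the least dimension of a counterexample.
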